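\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\e{\varepsilon}
\def\la{\lambda}
\def\E{\mathcal{E}}
\def\F{\mathcal{F}}
\def\K{\mathcal{K}}
\def\LL{\mathcal{L}}
\def\intr{\int_{\R^3}}

\begin{document}

\title[Symmetry in the Schr\"odinger-Poisson-Slater model]
{Symmetry and uniqueness of Schr\"odinger-Poisson-Slater minimizers up to the optimal mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Schr\"odinger-Poisson-Slater energy with the physical exponent $p=8/3$. We prove that the minimizer with prescribed mass exists, and is radial and unique up to translations and phases, for every mass up to the one where the energy per particle is least. At that mass the Coulomb repulsion is as large as the kinetic energy. As a consequence we find all the optimizers of a sharp interpolation inequality. We also show that the nonradial minimizers found by Ruiz in large balls consist of identical spherical droplets, equidistributed along the boundary.
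\end{abstract}

\maketitle

\section{Introduction}

Slater \cite{slater} proposed to replace the exchange term in the Hartree-Fock equations by a multiple of the cube root of the density. For a single orbital this leads to the equation
\begin{equation}\label{sps}
-\Delta u+\omega u+\la\Big(|u|^2\star\frac1{|x|}\Big)u=\mu|u|^{2/3}u\quad\text{in }\R^3,
\end{equation}
see \cite{bls,oscar}. The positive constants $\la,\mu$ can be set to $1$ by scaling. Write
$$T(u)=\intr|\nabla u|^2,\qquad M(u)=\intr|u|^2,\qquad P(u)=\intr|u|^{8/3},$$
$$D(u)=\intr\intr\frac{|u(x)|^2|u(x')|^2}{|x-x'|}\,dx\,dx'.$$
The ground states of mass $m$ are the minimizers for
$$\E_m=\inf\{\E(u):\ u\in H^1(\R^3,\mathbb C),\ M(u)=m\},\qquad \E=\tfrac12T+\tfrac14D-\tfrac38P.$$

Are ground states radial, and are they unique? The usual tools give no answer: Schwarz symmetrization lowers $T$ but raises $D$, and the system behind \eqref{sps} is not cooperative. Symmetry can in fact be lost. Ruiz \cite{ruiz} proved that the minimizers of a related functional in large balls are not radial, and Bellazzini and Ghimenti \cite{bg} proved that $\E_m$ lies below the radial infimum for large $m$.

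Ground states exist for small $m$ by S\'anchez and Soler \cite{oscar}, see also \cite{bs,cdss}. Georgiev, Prinari and Visciglia \cite{gpv} proved that they are radial if $m$ is sufficiently small. In that regime $D/T\to0$, and their proof perturbs the equation without Coulomb term. For the static equation the same two questions are raised in \cite{mmvs}. They were recently settled for the liquid drop model, the sharp interface relative of our problem, by Chodosh and Gianocca \cite{cg}. There the minimizer is a ball, whereas here no explicit candidate is available.

Our main result gives symmetry and uniqueness without any smallness of the Coulomb term.

\begin{theorem}\label{teo1}
There exist $m_0>0$ and positive, radial, strictly decreasing functions $U_m$, $0<m\le m_0$, with the following properties.
\begin{enumerate}
\item The minimizers for $\E_m$ are exactly the functions $e^{i\alpha}U_m(\cdot-x_0)$. After translations and changes of phase, every minimizing sequence converges to $U_m$ in $H^1$.
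\item The mass $m_0$ is optimal: for every $u\ne0$,
$$\frac{\E(u)}{M(u)}\ge\frac{\E_{m_0}}{m_0},$$
with equality only for $u=e^{i\alpha}U_{m_0}(\cdot-x_0)$. Moreover, $\frac14D(U_{m_0})=\frac12T(U_{m_0})$.
\end{enumerate}
\end{theorem}

Part (2) answers, for Slater's model, the question on the best binding energy that Frank and Lieb \cite{fl} asked for liquid drops. It also identifies a constant from \cite{ruiz}. Consider, on real functions,
$$I_\la=\tfrac12(T+M)+\tfrac\la4D-\tfrac38P.$$
By \cite[Theorem 1.6]{ruiz} there is $\la_0>0$ such that $\inf I_\la$ equals $0$ if $\la\ge\la_0$ and $-\infty$ if $\la<\la_0$. The unboundedness is a nonradial effect, but the threshold turns out to be the radial one.

\begin{theorem}\label{teo2}
We have $\la_0=-2\E_{m_0}/m_0$, and $I_\la$ is negative at some radial function for every $\la<\la_0$. Moreover,
\begin{equation}\label{sharp}
P(u)^3\le32\,\la_0\,M(u)\,T(u)\,D(u)\qquad\text{for all }u\in H^1(\R^3),
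\end{equation}
with equality if and only if $u=a\,U_{m_0}(b(\cdot-x_0))$, where $a\in\mathbb C$, $b>0$, $x_0\in\R^3$.
\end{theorem}

For $\la<\la_0$ and $R$ large, \cite[Theorem 1.7]{ruiz} shows by a comparison of energies that the minimizers of $I_\la$ in $H^1_0(B(0,R))$ are not radial. We can now describe them.

\begin{theorem}\label{teo3}
Let $0<\la<\la_0$ and $W(x)=\la^{-3/2}U_{m_0}(x/\sqrt\la)$. Let $u_R\ge0$ minimize $I_\la$ in $H_0^1(B(0,R))$. Then there are points $x_1^R,\dots,x_{N_R}^R$ such that, as $R\to\infty$, their mutual distances tend to infinity,
$$\Big\|u_R-\sum_{i=1}^{N_R}W(\cdot-x_i^R)\Big\|_{L^\infty}\to0,$$
$$\frac{N_R}R\to\frac{\la_0-\la}{m_0\sqrt\la},\qquad\frac{I_\la(u_R)}R\to-\frac{(\la_0-\la)^2}{4\la^3}.$$
The points $x_i^R/R$ become equidistributed on the unit sphere.
\end{theorem}

We do not decide what happens to the minimizers for $m>m_0$, and our estimates are specific to the exponent $8/3$.

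Let us describe the proof of Theorem \ref{teo1}. Given a decreasing radial solution $U$, we write any other positive solution as $u=U(\sqrt{2\Pi})$, with a suitable extension where $u>U(0)$. The goal is to show that $\Pi=\frac12|x-x_0|^2$. Testing the equation with $u^{-1}\operatorname{div}(u^2\nabla\Pi)$ makes the Coulomb term local. Bochner's formula then writes the difference of the energies as the sum of a square, a term controlled by optimal transport, and a quadratic form whose coefficients depend only on $U$. Most of the work goes into constructing radial solutions for which that form is positive definite.

Several ideas are borrowed. Rigidity through an integrated Bochner formula is the method of \cite{gs,be,del}, where the reference solution is explicit. That the Coulomb energy has a local derivative along nonlinear diffusions is used in \cite{ccl}. Lemma \ref{transport} follows the method of \cite{cnv}. Theorem \ref{teo3} is related to the results on dilute liquid drops in \cite{kmn,fls}, and uses a cutting argument in the spirit of \cite{lo}.

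Section 2 fixes the notation and gives a compactness lemma. In Section 3 we construct the radial solutions. Section 4 compares them with arbitrary positive solutions and proves Theorems \ref{teo1} and \ref{teo2}. Theorem \ref{teo3} is proved in Section 5.

\section{Preliminaries}

We use the following conventions and standard facts.
\begin{itemize}
\item A \emph{positive solution} is a positive $H^1$ solution of \eqref{sps} for some $\omega>0$. It is smooth and decays exponentially. By the Harnack inequality and Schauder estimates, $|\nabla^ku|\le C_ku$.
\item A change of variables $u\mapsto au(b\,\cdot)$ reduces \eqref{sps} to $\la=\mu=1$. It multiplies the mass by $(\la/\mu)^{3/2}$.
\item If $\la=\mu=1$, the Nehari and Pohozaev identities (see \cite{jfa}) give $T+\omega M+D=P$ and $T+\frac14D=\frac38P$. So positive solutions satisfy
\begin{equation}\label{poh}
\E=-\tfrac12T,\qquad\omega M=3T-\tfrac12P.
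\end{equation}
\end{itemize}

For $c>0$ let $\F_c=\E+cM^3$. Since $P\le CT^{1/2}M^{5/6}$, this functional is coercive on $H^1$, and $\inf\F_c\to0$ as $c\to\infty$. The infimum is concave, hence continuous, in $c$.

\begin{lemma}\label{cc}
Let $v_n$ be a minimizing sequence for $\F_c$. Along a subsequence there is an at most countable family of positive solutions $u_k$ of \eqref{sps}, with $\la=\mu=1$, each a weak limit of translates of $v_n$ up to a phase, with the following property. If $\bar T,\bar M,\bar P$ denote the sums of $T(u_k),M(u_k),P(u_k)$, then $T(v_n)\to\bar T$, $M(v_n)\to\bar M$, and
\begin{equation}\label{infF}
\inf\F_c=-\tfrac12\bar T+c\bar M^3=-\tfrac1{12}\bar P.
\end{equation}
\end{lemma}

\begin{proof}
We use the profile decomposition of bounded sequences in $H^1$ \cite{hk}. Along a subsequence there are points $x_n^k$, with $|x_n^k-x_n^l|\to\infty$ for $k\ne l$, such that $v_n(\cdot+x_n^k)\rightharpoonup u_k\neq0$ and $P(v_n)\to\sum P(u_k)$. Lower semicontinuity of $T$, $M$ and $D$ on large disjoint balls gives
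$$\inf\F_c\ge\sum\E(u_k)+c\Big(\sum M(u_k)\Big)^3.$$
The opposite inequality holds for every family that is square summable in $H^1$, as one sees by placing its members far apart. Hence $T(v_n)\to\bar T$, $M(v_n)\to\bar M$, and both $(u_k)$ and $(|u_k|)$ minimize the right-hand side. So $|u_k|$ solves \eqref{sps} with $\omega=6c\bar M^2$. It is positive by the maximum principle, and $T(u_k)=T(|u_k|)$ forces a constant phase. Finally, \eqref{infF} follows from \eqref{poh}.
\end{proof}

\section{The radial case}

We describe a decreasing radial function $U(r)$ through
$$\sigma=-\log U,\qquad t=\frac{r^2}2,\qquad h=\frac{d\sigma}{dt},\qquad s=r^2h,\qquad\nu=\frac d{dt}\frac1h.$$
The Gaussian has $\nu=0$, and $(1+r^2)^{-k}$ has $\nu=1/k$. Our unknown is $\nu$ as a function of $s$, in the set
$$\K=\{\nu\in C([0,\infty)):0\le\nu\le\bar\nu\},\qquad
\bar\nu(s)=\begin{cases}\frac14+\frac1{400}(2-s)_+^2,&s\le6,\\[2pt] \frac3{2s},&s\ge6.\end{cases}$$
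We write $\e=s\nu$, so that $\nu\le0.26$ and $\e\le3/2$. Given $\nu\in\K$, the profile is recovered by
$$\sigma=\int_0^s\frac{ds}{2-\e},\qquad h=\exp\Big(-\int_0^\sigma\nu\,d\sigma\Big),\qquad r=\sqrt{s/h},\qquad U=e^{-\sigma}.$$
A prime stands for $d/ds$ and a dot for $d/d\sigma$. Thus
$$\dot g=(2-\e)g',\qquad s\dot g=r\frac{dg}{dr},\qquad\dot t=\frac1h.$$
Arguments and intervals refer to the variable $s$. We have $s/2\le\sigma\le2s$, $1-0.13s\le h\le1$ and $1/h\le C(1+s)^3$. In particular $U\ge e^{-r^2/2}$, and all integrals below converge uniformly in $\K$.

Let $q(r)=\int_0^rU^2r^2dr$, and define
$$j=3-\frac{r^3U^2}q,\qquad b_1=\frac{c_1q}{r^3h^2},\qquad b_2=\frac{c_2U^{2/3}}h.$$
The constants $c_i$ are fixed by $\langle b_i\rangle=1$, where $\langle\cdot\rangle$ is the mean for the measure $|\nabla U|^2r^2dr=r^4h^2U^2dr$. Then
\begin{equation}\label{odes}
s\frac{dj}{d\sigma}=(3-j)(2s-j),\qquad\dot b_1=\Big(2\nu-\frac js\Big)b_1,\qquad\dot b_2=\Big(\nu-\frac23\Big)b_2.
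\end{equation}
Finally, put
$$\LL g=\frac1{r^4h^2U^2}\frac d{dr}(r^5h^2U^2g)=s\dot g+(5-2s-2\e)g,$$
$$y_i=\frac1{r^5h^2U^2}\int_0^r(b_i-1)r^4h^2U^2dr,\qquad e_i=\frac{1-b_i+5y_i}s.$$
The $y_i$ are bounded in $C^1_{loc}([0,\infty))$, uniformly in $\K$, and
\begin{equation}\label{ye}
\LL y_i=b_i-1,\qquad\dot y_i=2(1+\nu)y_i-e_i,\qquad5y_i(0)=b_i(0)-1.
\end{equation}

We will often use the following \emph{comparison principle}. Let $g$ be continuous and $s\dot g+ag\ge0$, with $a$ continuous and $a(0)>0$. Then $g\ge0$, because the integrating factor vanishes at $0$. The same holds to the right of any $s_0>0$ with $g(s_0)\ge0$, without a condition on $a$.

The next two lemmas hold for every $\nu\in\K$. We write $\psi(s)=\frac3{2s}+\frac3{4s^2}$.

\begin{lemma}\label{lem1}
\begin{enumerate}
\item $j$ is increasing, $j\le\frac43s$, and $j\ge\frac65s-\frac17s^2$ on $[0,\frac{21}5]$.
\item $b_1(0)<3$, $b_2(0)<\frac94$, and $y_1\le3y_2$.
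\item $2sy_1\le1+\psi-b_1$ and $2sy_2\le1+\psi-\big(\frac34+\frac{27}{32s}\big)b_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The function $\frac43s$ is a supersolution of the first equation in \eqref{odes}. The function $g=\frac65s-\frac17s^2$ is a subsolution where $g'\ge0$, since
$$(3-g)(2s-g)-2sg'=s^2\Big(\frac15-\frac s7\Big)^2.$$
Monotonicity follows from $j<\min\{3,2s\}$.

(2) From $1/h\le e^{0.26\sigma}$ we get $r^2\le\sigma(1+e^{0.26\sigma})$. An integration by parts and the Cauchy-Schwarz inequality give
$$\int_0^\infty r^4h^2U^2dr=\frac12\int_0^\infty(3-\e)e^{-2\sigma}r\,d\sigma\le\kappa\int_0^\infty r^4e^{-r^2}dr,$$
where $\kappa^2=\frac12(1+0.87^{-3/2})<\frac98$. The left-hand side equals each of
$$3b_1(0)\int_0^\infty rqU^2dr,\qquad\frac98b_2(0)\int_0^\infty r^2U^{8/3}dr,\qquad\frac{b_2(0)^2}{\langle b_2^2\rangle}\int_0^\infty r^4U^{10/3}dr.$$
Inserting $U\ge e^{-r^2/2}$ we find
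$$b_1(0)\le2^{3/2}\kappa<3,\qquad b_2(0)\le(\tfrac43)^{5/2}\kappa<\tfrac94,\qquad\frac{b_2(0)^2}{\langle b_2^2\rangle}\le(\tfrac53)^{5/2}\kappa<4.$$

Let $\hat b=b_2^2/\langle b_2^2\rangle$. By (1), $b_1/\hat b$ is nondecreasing, so $\hat b-b_1$ can only change sign from $+$ to $-$. The same is true of $3b_2-\hat b-2$. Indeed, this is a concave function of the decreasing quantity $b_2$, and it is nonnegative at $s=0$: use $\langle b_2^2\rangle\ge1$ if $1\le b_2(0)\le2$, and $\hat b(0)<4$ otherwise. Both functions have mean zero, so their integrals over $(0,r)$ are nonnegative. Adding them gives $3y_2-y_1\ge0$.

(3) We compute
$$\LL\frac{1+\psi}{2s}=-1-\frac\e{2s}+\frac{3(\e-1)}{8s^3}\le-1,\qquad\LL\frac{b_1}{2s}=\frac{3-j+\e-2s}{2s}\,b_1\ge-b_1,$$
$$\LL\Big(\frac{3b_2}{8s}+\frac{27b_2}{64s^2}\Big)=\Big(\frac{27(1+\e)}{64s^2}-1\Big)b_2\ge-b_2.$$
Let $2sg$ be the left side minus the right side of either inequality. Then $\LL g\ge0$, so $r^5h^2U^2g$ increases to $0$. Hence $g\le0$.
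\end{proof}

\begin{lemma}\label{lem2}
Let $\bar b=1-\frac15(2s-5)\psi=\frac25+\frac6{5s}+\frac3{4s^2}$. For $i=1,2$:
\begin{enumerate}
\item $0<y_i<\frac47$;
\item $e_i\ge2y_i$ on $[0,6]$, and $e_1\ge\frac97y_1+\frac1{12}$ on $[0,3]$;
\item $b_i\le\min\{\bar b,\frac78\}$ on $[3,6]$, and $b_i\le\frac35$ on $[6,\infty)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: decay of $b_1$.} By \eqref{odes} and Lemma \ref{lem1}(1), $b_1$ decreases on $[0,4]$. For $s\ge3$,
$$r\frac d{dr}\Big[q+r^3U^2\Big(\frac1{2s}+\frac3{4s^2}\Big)\Big]=r^3U^2\,\frac{9-2(2-\e)(s+3)}{4s^2}\le0.$$
Since $3-j(3)\le\frac{24}{35}$, this gives $q\le\frac{41}{35}q|_{s=3}$. Next, $r^3h^2=\sqrt{s^3h}$. The function $h/(8-s)$ is nondecreasing on $[3,6]$, and so is $s^3h$ on $[6,\infty)$. Therefore, with $\bar s=\min\{s,6\}$,
\begin{equation}\label{tail}
b_1(s)\le\frac{41}{35}\,b_1(3)\sqrt{\frac{135}{\bar s^3(8-\bar s)}},\qquad s\ge3.
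\end{equation}
In particular $b_1\le b_1(3)$ for all $s\ge3$. If $b_1(3)<1$, then $b_1-1$ changes sign once, and $y_1>0$ everywhere. Otherwise $b_1\ge1$ on $[0,3]$. In both cases $y_1\ge0$ on $[0,3]$.

\medskip
\emph{Step 2: $i=1$, $s\le3$.} Let
$$K=\tfrac{16}7s-\tfrac13s^2,\qquad N=0.096s-0.003s^2,\qquad g=se_1-Ky_1-N.$$
By \eqref{odes} and \eqref{ye},
\begin{multline*}
s\dot g+(5-K+j-2\e)g=y_1\big[(5-K)(2s+j-K)-s\dot K\big]\\
+\big[(1-N)(j-2\e)-(5-K)N-s\dot N\big].
\end{multline*}
Insert the lower bound for $j$. The first bracket is at least $s^2(\frac{48}{245}-\frac{32}{245}s+\frac4{63}s^2)\ge0$. The second one, divided by $s$, is affine in $\nu$ with slope in $[-2,0]$. Evaluating at $\nu=\frac14$, we see that it is at least
$$0.028+0.06s-0.0246s^2+0.00057s^3-2(\bar\nu-\tfrac14).$$
The cubic is concave on $[0,3]$, exceeds $0.02$ at $s=0$ and $s=2$, and is positive at $s=3$. So $g\ge0$, and
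\begin{equation}\label{e1}
e_1\ge\Big(\frac{16}7-\frac s3\Big)y_1+\frac1{12}\quad\text{on }[0,3].
\end{equation}
At $s=3$, $g\ge0$ reads $b_1\le0.739+\frac87y_1$, and Lemma \ref{lem1}(3) reads $6y_1\le\frac{19}{12}-b_1$. Hence $b_1(3)<\frac78$, and $y_1>0$ by Step 1.

\medskip
\emph{Step 3: $i=1$, parts (2) and (3).} Now \eqref{tail} gives $b_1\le11.91/\sqrt{\bar s^3(8-\bar s)}$, which is less than $\frac35$ for $s\ge6$. On $[4,6]$, convexity of $s\bar b$ yields
$$\bar b\sqrt{s^3(8-s)}\ge\big(2.9875+0.35(s-4)\big)\sqrt{s(8-s)}\ge11.95.$$
The middle term is log-concave, so the last inequality need only be checked at the endpoints. On $[3,4]$,
$$\Big(\log\frac{b_1}{\bar b}\Big)'\le\Big(\frac2s-\frac{16s+24}{8s^2+24s+15}\Big)-\frac{0.7-s/7}{2-s/4}\le0.004,$$
again by checking the endpoints, since the middle term is convex. At $s=3$ we have $\log(b_1/\bar b)<-0.009$. This proves (3).

By Lemma \ref{lem1}(3),
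\begin{equation}\label{back}
s(e_1-2y_1)\ge5y_1-\psi.
\end{equation}
So to prove $e_1\ge2y_1$ we may assume $y_1\le\psi/5$. On $[3,6]$ we then have $s(e_1-2y_1)\ge\bar b-b_1\ge0$. On $[0,3]$ we use \eqref{e1} and
$$\Big(\frac s3-\frac27\Big)\frac\psi5=\frac1{10}-\frac1{28s}-\frac3{70s^2}\le\frac1{12}.$$

\medskip
\emph{Step 4: $i=2$.} As $b_2$ decreases, $y_2>0$. Let
$$\Theta=s(e_2-2y_2)=1-b_2+(5-2s)y_2.$$
Wherever $\Theta\le0$, Lemma \ref{lem1}(3) gives
\begin{equation}\label{sy}
sy_2\le\frac{8s^2+21s+24}{16s^2+66s+135},
\end{equation}
which is at most $\frac13$ on $[0,3]$ and at most $\frac25$ on $[0,6]$. Moreover,
$$\dot\Theta+\Big(\frac5s-\frac43-\nu\Big)\Theta=\frac23-\nu+\Big(5\nu-\frac23-\frac43s\Big)y_2.$$
The right-hand side is positive if $s\le3$, $sy_2\le\frac13$ and $y_2<\frac13$, as one checks at $\nu=0$ and $\nu=0.26$. Since $y_2(0)<\frac14$, we get $\Theta>0$ for small $s>0$.

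Suppose that $\Theta$ has a first zero $s_1\in(0,3]$. By \eqref{ye}, $h^2y_2$ is nonincreasing up to $s_1$, so $y_2(s_1)<\frac14(0.87)^{-2}<\frac13$ if $s_1\le1$. If $s_1>1$, then $y_2(s_1)<\frac13$ by \eqref{sy}. Thus $\dot\Theta(s_1)>0$, which is absurd.

Hence $\Theta>0$ on $(0,3]$, and in particular $b_2(\frac52)<1$. For $s\ge\frac52$ we have $b_2'\le-0.3\,b_2$. So for $s\ge3$,
$$b_2\le e^{-0.3(s-5/2)}\le\tfrac15+\tfrac2s\le\min\{\bar b,\tfrac78\},$$
which gives (3). Together with $sy_2\le\frac25$, the bound $b_2\le\frac15+\frac2s$ also excludes $\Theta<0$ on $[3,6]$.

\medskip
\emph{Step 5: $y_i<\frac47$.} For $s\ge2$, Lemma \ref{lem1}(3) gives $y_i<\frac12$. By (2), $h^2y_i$ is nonincreasing on $[0,6]$. Since $y_1(0)<\frac25$ and $y_2(0)<\frac14$, this settles $y_1$ on $[0,1]$ and $y_2$ on $[0,2]$. If $y_1=\frac47$ at a point of $[1,2]$, then \eqref{ye} and \eqref{back} give $\dot y_1\le0.52\cdot\frac47-\frac{17}{56}<0$ there. So that value is never reached.
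\end{proof}

We now solve the equation. The parameter $\theta$ will be the ratio of the Coulomb energy to the kinetic energy.

\begin{proposition}\label{branch}
There is a connected set of pairs $(\theta,\nu)\in[0,1]\times\K$, meeting both $\theta=0$ and $\theta=1$, such that
\begin{equation}\label{fix}
\nu=(2+\theta)y_2-\theta y_1.
\end{equation}
If $\theta>0$, then $U$ is a positive solution of \eqref{sps} with $4\pi\la=\theta c_1$ and $\mu=\frac32(2+\theta)c_2$, and
\begin{equation}\label{ratios}
\la D(U)=2\theta\,T(U),\qquad c_2P(U)=\tfrac89T(U),\qquad\omega M(U)=\tfrac{5-2\theta}3T(U).
\end{equation}
\end{proposition}

\begin{proof}
Let $\tilde\nu$ be the right-hand side of \eqref{fix}. It is nonnegative, because $y_1\le3y_2$, and
\begin{equation}\label{Lnu}
\LL\tilde\nu+2=(2+\theta)b_2-\theta b_1.
\end{equation}
The map $(\theta,\nu)\mapsto\min\{\tilde\nu,\bar\nu\}$ from $[0,1]\times\K$ to the closed convex set $\K$ is continuous and compact for the uniform norm. The fixed points of such a map contain a connected set joining $\theta=0$ to $\theta=1$ \cite{ls,browder}. We show that $\tilde\nu\le\bar\nu$ at every fixed point.

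At points $s\ge6$ where $g=s\tilde\nu-\frac32\ge0$ we have $\e=\frac32$, and so
$$s\dot g\ge(2s-\tfrac32)g+s(1-b_1)-\tfrac94\ge(2s-\tfrac32)g+0.15.$$
If there were such a point, $g$ would tend to infinity. This contradicts Lemma \ref{lem1}(3).

Suppose next that $g=\tilde\nu-\bar\nu$ has a positive maximum on $[0,6]$, at $s_0<6$. Near $s_0$ we have $\nu=\bar\nu$. Apply the operator $\frac d{d\sigma}+\frac23-\nu$, which annihilates $b_2$, to \eqref{Lnu}; at $s_0=0$ or $2$ we use derivatives from the right. At $s_0$ the contribution of $\LL g$ is at most
$$\big[(\tfrac23-\nu)(5-2s-2\e)-2(2-\e)(1+\nu+s\nu')\big]g<0.$$
Computing the contribution of $\LL\nu+2$, we obtain at $s_0$
\begin{equation}\label{contra}
S<\theta b_1\Big(\frac23+\nu-\frac js\Big),
\end{equation}
where
\begin{multline*}
S=9\nu^2+\tfrac83\nu-\tfrac43+2s\nu(1+\nu)(\tfrac23-2\nu)\\
-s(2-\e)^2\nu''-(2-\e)(7-\tfrac43s-7\e-s^2\nu')\nu'.
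\end{multline*}

If $s_0<2$, put $\xi=(2-s)^2/400$. The first line of $S$ is at least $\frac5{48}(s-1)+5\xi$, and the second is at least $-\frac s{50}+10\xi$. Their sum exceeds $0.016$. On the other hand $b_1<3$, and
$$\tfrac23+\nu-\tfrac js\le\tfrac s7-\tfrac{17}{60}+\xi\le\tfrac1{420}.$$
This contradicts \eqref{contra}.

If $s_0\ge2$, then $S=\frac5{48}(s-1)$. On $[2,\frac52]$ we have $b_1\le1+\psi<2$ and $2(\frac s7-\frac{17}{60})\le S$. On $[\frac52,6]$ we have $b_1\le1$, because $e_1\ge2y_1$. There $\frac{11}{12}-\frac js\le S$ amounts to $j\ge s(49-5s)/48$. This follows from Lemma \ref{lem1}(1), which also gives $j\ge2.52$ for $s\ge\frac{21}5$. So \eqref{contra} fails again, and \eqref{fix} is proved.

By \eqref{fix} and a bootstrap, $U$ is a smooth function of $t\ge0$. Set
\begin{equation}\label{VU}
V=\mu U^{2/3}+\frac{\Delta U}U=h\big(\tfrac32(2+\theta)b_2-3+s+\e\big).
\end{equation}
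From \eqref{odes} and \eqref{Lnu} we get $\dot V=-\theta hb_1$, that is, $dV/dr=-4\pi\la q/r^2$. Hence $V=\omega+\la U^2\star|x|^{-1}$ for a constant $\omega$. The conditions $\langle b_i\rangle=1$ give the first two identities in \eqref{ratios}. Testing the equation with $U$ gives the third, so $\omega>0$.
\end{proof}

For a solution of \eqref{fix} we put
$$(b,y,e)=\theta(b_1,y_1,e_1)+(1-\theta)(b_2,y_2,e_2),\qquad z=3y_2=\nu+y,$$
$$A=\tfrac49sz+\tfrac12b_2-\tfrac13,\qquad B=\nu+3y,\qquad w=\tfrac32hU^2(1-A).$$
From \eqref{odes} and \eqref{ye},
\begin{equation}\label{A}
\dot A=(2+\nu)A-\tfrac23-\nu-\tfrac43y,\qquad\dot w=-2hU^2(1-y).
\end{equation}

\begin{proposition}\label{pos}
We have $w>0$, $A>\frac13$ and $B^2<4Ae$ on $[0,\infty)$. Moreover, $\frac1{40}<y(0)<\frac25$.
\end{proposition}

\begin{proof}
By \eqref{A}, both $w$ and $hU^2(A-\frac13)$ decrease strictly to $0$, so they are positive.

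\medskip
{\bf Claim:} $A\ge\frac13+\frac14z$ everywhere, and $A\ge\frac16+\frac56z$ where $z>\frac38$.

\medskip
The function $\Gamma=A-\frac16-\frac56z$ vanishes at $0$, and
$$\dot z=\Big(2\nu-\frac23\Big)z+\frac{6\Gamma}s,\qquad\dot\Gamma+\Big(\frac5s-2-\nu\Big)\Gamma=F:=\frac89z-\frac13+\nu\Big(\frac12-\frac56z\Big).$$
Suppose $\Gamma(s_1)<0$, and let $s_0$ be the last zero of $\Gamma$ before $s_1$. Then $z$ decreases on $[s_0,s_1]$. If $z(s_1)>\frac38$, then $F>0$ on this interval, against the comparison principle. This proves the second assertion. If $z(s_1)\ge\frac27$ and $s_1\le\frac65$, then on the same interval
$$F\ge-\tfrac5{63}>-\tfrac1{50}(7-2s-2\e).$$
Applying the comparison principle to $\Gamma+s/50$, we get in this case
\begin{equation}\label{Gam}
\Gamma(s_1)\ge-s_1/50.
\end{equation}

Now let $G=A-\frac13-\frac14z=\Gamma+\frac7{12}(z-\frac27)$. It satisfies
$$\dot G=(2+\nu)G-\frac32\Big(\frac49y+\frac16\nu z+\frac\Gamma s\Big).$$
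The last parenthesis is positive at every positive zero of $G$. This is clear if $\Gamma\ge0$. Otherwise $\frac27<z\le\frac38$, and $\nu\le0.26$ gives
$$\tfrac49y+\tfrac16\nu z\ge\tfrac1{42}+0.487(z-\tfrac27).$$
This exceeds $-\Gamma/s$: use $-\Gamma=\frac7{12}(z-\frac27)$ if $s\ge\frac65$, and \eqref{Gam} if $s\le\frac65$. So once $G$ is negative it stays negative. But for large $s$ we have $\Gamma>0$, since $z\to0$. Then $hU^2G$ decreases to $0$, and $G>0$. The Claim follows.

\medskip
In particular $z(0)\ge\frac27$, so $y(0)\ge\frac27-0.26>\frac1{40}$. Lemma \ref{lem1}(2) gives $y(0)<\frac25$. It remains to prove $B^2<4Ae$.

\medskip
\emph{The range $s\le6$.} Let $(\nu_*,y_*)$ be $(0.26,0.06)$ if $s\le3$, and $(0.25,0.05)$ if $3<s\le6$. Then $\nu\le\nu_*$, and
\begin{equation}\label{elow}
e\ge\max\{2y,\ \tfrac65y+\tfrac45y_*\}.
\end{equation}
It suffices to check \eqref{elow} for each pair $(y_i,e_i)$, and by Lemma \ref{lem2}(2) only when $y_i<y_*$.
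\begin{itemize}
\item For $s\le3$ and $i=1$ it follows from Lemma \ref{lem2}(2).
\item For $s\le3$ and $i=2$ this case does not occur. Indeed, $e_2\ge2y_2$ means $A\le\frac16+\frac56z+\frac19sz$, so the Claim gives $y_2\ge\frac2{33}$.
\item For $3<s\le6$, Lemma \ref{lem2}(3) gives $1-b_i\ge\max\{\frac s{25},\frac{2s-5}{20}\}$. Hence $1-b_i+5\eta\ge s(\frac65\eta+\frac1{25})$ at $\eta=0$ and $\eta=\frac1{20}$, and therefore at $\eta=y_i$.
\end{itemize}

If $z>\frac38$, then by the Claim and \eqref{elow} we need
$$\nu^2-\tfrac23\nu y+\tfrac73y^2-\tfrac43y<0.$$
This convex function vanishes at $(0,\frac47)$ and is negative at the other vertices of $[0,0.26]\times[0.115,\frac47]$. As $y<\frac47$, we are done.

If $z\le\frac38$ and $y\ge y_*$, we need
$$\nu^2+4\nu y+7y^2-\tfrac83y<0.$$
This convex function is negative at the vertices $(0,y_*)$, $(0,\frac38)$, $(\nu_*,y_*)$, $(\nu_*,\frac38-\nu_*)$.

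If $y\le y_*$, then $B^2/(4A)\le(\nu_*+3y)^2/(\frac43+\nu_*+y)$. This is convex in $y$, and smaller than $\frac65y+\frac45y_*$ at $y=0$ and at $y=y_*$.

\medskip
\emph{The range $s\ge6$.} Put $Y=sy$. Lemmas \ref{lem1}(3) and \ref{lem2}(3) give
$$1-b\ge n:=\max\{0.4,\ 2Y-0.34\},$$
so $Y\le0.67$. By the Claim and $\nu\le\frac3{2s}$, it suffices that
$$\Big(\frac32+3Y\Big)^2<\Big(\frac43s+\frac32+Y\Big)\Big(n+\frac{5Y}s\Big).$$
For fixed $Y$ the right-hand side increases with $s\ge6$. At $s=6$, the right side minus the left side is concave in $Y$ on $[0,0.37]$ and on $[0.37,0.67]$, and it is positive at the three endpoints.
\end{proof}

\section{A lower bound for the energy of positive solutions}

By \eqref{poh}, an upper bound for $T$ on solutions is a lower bound for their energy. The following estimate is the core of the paper.

\begin{theorem}\label{main}
Let $U$ be given by Proposition \ref{branch}, with $\theta\in(0,1]$ and parameters $\omega,\la,\mu$. Let $u$ be a positive solution of \eqref{sps} with the same $\la,\mu$ and any positive frequency. If $\theta<1$, assume that $P(u)\le P(U)$. Then
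\begin{equation}\label{ineq}
\omega M(u)-T(u)\ge\big(\omega M(U)-T(U)\big)\frac{P(u)}{P(U)},
\end{equation}
with equality only if $u$ is a translate of $U$.
\end{theorem}

Since $u$ may exceed $U(0)=1$, we first extend the coefficients to $\sigma<0$. There we write $\rho=U^2=e^{-2\sigma}>1$ and set
$$t=\sigma,\quad h=1,\quad\nu=0,\quad y=y_0,\quad e=2y_0,\quad b_2=c_2\rho^{1/3},\quad s=\tfrac94(1-\rho^{4/9}).$$
Here $y_0,\nu_0$ denote the values at the origin of the functions of Section 3. We continue $A$ by \eqref{A} and keep the definitions of $B$ and $w$. Thus, for $\sigma<0$,
\begin{equation}\label{Aext}
6A=a_\infty+\frac{a-a_\infty}\rho,\qquad a=1+5\nu_0+5y_0,\qquad a_\infty=2+4y_0.
\end{equation}
Both $a/6$ and $a_\infty/6$ lie in $(\frac98y_0,1)$. So $w>0$ and $B^2<4Ae$ hold for all real $\sigma$. The equations \eqref{A} and $\dot y=2(1+\nu)y-e$ remain valid.

From now on all these functions are evaluated at $\sigma=-\log u(x)$. We define
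$$\Pi=t(-\log u),\qquad L=\Delta\Pi,\qquad Q=h|\nabla\Pi|^2.$$
For $u=U$ we have $\Pi=\frac12|x|^2$, $L=3$ and $Q=s$.

\begin{lemma}\label{transport}
If $P(u)\le P(U)$, then $\intr u^{8/3}(Q+s)\ge\frac94P(u)$.
\end{lemma}

\begin{proof}
Let $n=P(u)/P(U)\le1$. By \cite{brenier,mccann} there is a convex function $\varphi$ whose gradient pushes $u^{8/3}dx$ onto $nU^{8/3}dx$. Its Alexandrov Hessian satisfies $u^{8/3}=nU^{8/3}(\nabla\varphi)\det\nabla^2\varphi$ almost everywhere.

The function $g(t)=e^{8\sigma/9}$ is convex, because $\nu<\frac89$. Put $\tau=\frac12|\nabla\varphi|^2$. By the arithmetic-geometric mean inequality,
$$\operatorname{tr}\nabla^2\varphi\ge\frac{3g(\tau)}{g(\Pi)}\ge3+\frac83h\tau-\frac43s.$$
In the last step we used the tangent to $g$ at $\Pi$ if $\Pi\ge0$, and at $0$ if $\Pi<0$. The trace is bounded by the distributional Laplacian of $\varphi$, and $u^{8/3}\tau$ is integrable. Hence
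$$\intr u^{8/3}\operatorname{tr}\nabla^2\varphi\le\frac83\intr u^{8/3}h\nabla\Pi\cdot\nabla\varphi\le\intr u^{8/3}\Big(\frac43Q+\frac83h\tau\Big).$$
The two estimates give the lemma.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{main}}]
\emph{Step 1: an identity.} Each vector field whose divergence we integrate below is locally Lipschitz. The field and its divergence are bounded by $Cu^2(1+|\log u|)^C$, so no boundary terms appear.

The function
$$V_u=\mu u^{2/3}+\frac{\Delta u}u=\mu u^{2/3}-h\big(L-(1+\nu)Q\big)$$
satisfies $-\Delta V_u=4\pi\la u^2$. Let $p(t)=\int_t^\infty U^2dt$. Then $-\Delta p(\Pi)=\operatorname{div}(u^2\nabla\Pi)=u^2(L-2Q)$. We multiply by $V_u$ and integrate by parts:
\begin{equation}\label{id1}
\intr hu^2\Big[(L-2Q)\big(L-(1+\nu)Q\big)-(2+\theta)b_2Q+\frac{4\pi\la p}h\Big]=0.
\end{equation}

Next, integrate the divergence of
$$w\,(L\nabla\Pi-\nabla^2\Pi\,\nabla\Pi)+\tfrac12w_t|\nabla\Pi|^2\nabla\Pi.$$
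The first parenthesis equals $h^{-2}(\Delta\sigma\nabla\sigma-\nabla^2\sigma\nabla\sigma)$, so it is not affected by the jump of $\nu$ at $\sigma=0$. We have $w_t=-2h^2U^2(1-y)$ and $w_{tt}=2h^3U^2(2+2\nu-e)$. This gives Bochner's formula in the form
\begin{multline}\label{id2}
\intr w\Big|\nabla^2\Pi-\frac L3\,\mathrm{Id}\Big|^2\\
=\intr hu^2\big[(1-A)L^2-3(1-y)LQ+(2+2\nu-e)Q^2\big].
\end{multline}

Finally, let $H(\sigma)$ be locally Lipschitz, with $H$ and $\dot H$ of polynomial growth as $\sigma\to+\infty$. The field $hu^2H\nabla\Pi$ gives
\begin{equation}\label{id3}
\intr hu^2\big[HL+(\dot H-(2+\nu)H)Q\big]=0.
\end{equation}

Since $T(u)=\intr hu^2Q$, the three identities add up to
\begin{equation}\label{id}
\omega M(u)-T(u)=\intr w\Big|\nabla^2\Pi-\frac L3\,\mathrm{Id}\Big|^2+\intr hu^2\,\mathcal P+(1-\theta)c_2\intr u^{8/3}\Big(Q+s-\frac32\Big),
\end{equation}
where
$$\mathcal P=AL^2-BLQ+eQ^2+HL+\big(\dot H-(2+\nu)H-1-3b_2\big)Q+Z,$$
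$$Z=\frac{\omega+4\pi\la p}h-(1-\theta)b_2\Big(s-\frac32\Big).$$
We now choose $H$ so that $\mathcal P\ge0$.

\medskip
\emph{Step 2: $\sigma\ge0$.} Take $H=sB-6A$. From \eqref{A} and $\LL B=3b_2+2b-5$ we get
$$\dot H-(2+\nu)H-1-3b_2=3B-2se.$$
By Newton's theorem, the function in \eqref{VU} is $V=\omega+4\pi\la p+\theta hsb_1$. Therefore
$$Z=\tfrac92b_2-3+s+\e-sb=9A-3sB+s^2e.$$
Altogether,
\begin{equation}\label{square}
\mathcal P=A(L-3)^2-B(L-3)(Q-s)+e(Q-s)^2.
\end{equation}
This form is positive definite by Proposition \ref{pos}.

\medskip
\emph{Step 3: $\sigma<0$.} Put $\beta=b(0)=1+5y_0$ and $\xi=\rho^{7/9}-1>0$. Since $\rho-1\ge\frac97\xi$ and $\rho^{1/3}-1\le\frac37\xi$,
$$Z=\tfrac32a+\tfrac32\theta b_1(0)(\rho-1)+(1-\theta)c_2\big(\tfrac94\rho^{7/9}-\tfrac34\rho^{1/3}-\tfrac32\big)\ge\tfrac32\big(a+\tfrac97\beta\xi\big).$$
Define $k>0$ by $6Ak^2=a+\frac97\beta\xi$, and take $H=-6Ak$. At $\sigma=0$ this agrees with the choice in Step 2. Using \eqref{Aext} and $3c_2=a+2$, we find
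$$\mathcal P\ge A(L-3k)^2-B(L-3k)Q+eQ^2+\frac Xk\,Q,$$
$$X=(3-\beta)k^2+a+\beta+\tfrac{16}7\beta\xi-k-(a+2)k\rho^{1/3}.$$
It remains to prove $X\ge0$. Write $k^2=1+\frac97\zeta\xi$. The inequalities $2k\le k^2+1$ and $2k\rho^{1/3}\le k^2+1+\frac67\xi$ give
\begin{equation}\label{X}
X\ge\frac\xi{14}\big[14+130y_0-30\nu_0-45(\nu_0+3y_0)\zeta\big].
\end{equation}
By \eqref{Aext}, with $d=a-a_\infty\le0.3+y_0$,
$$\zeta=\frac{\beta+d\eta}{a_\infty+d/\rho},\qquad\text{where}\quad\frac1\rho\le\eta:=\frac{7(1-1/\rho)}{9\xi}\le\rho^{-7/9}\le\frac29+\frac7{9\rho}.$$
This quotient increases with $d$, because $\eta\ge1/\rho$ and $a_\infty\ge\beta$. Replace $d$, and then $\eta$, by their upper bounds. The result is a monotone function of $1/\rho\in[0,1]$, so
$$\zeta\le\max\Big\{\frac{1.3+6y_0}{2.3+5y_0},\ \frac{48+235y_0}{45(2+4y_0)}\Big\}.$$
As $\nu_0\le0.26$, the bracket in \eqref{X} is nonnegative provided that
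$$84.3y_0-160y_0^2\ge0.95\qquad\text{and}\qquad79.7y_0-185y_0^2\ge0.08.$$
Both hold for $\frac1{40}\le y_0\le\frac25$.

\medskip
\emph{Step 4: conclusion.} By \eqref{id} and Lemma \ref{transport}, which is not needed if $\theta=1$,
$$\omega M(u)-T(u)\ge\tfrac34(1-\theta)c_2P(u).$$
By \eqref{ratios}, this is \eqref{ineq}. In case of equality the traceless Hessian of $\Pi$ vanishes, so $\nabla^2\Pi$ is a constant multiple of the identity. By \eqref{square}, $\Delta\Pi=3$ and $|\nabla\Pi|^2=2\Pi$ on the nonempty open set $\{u<1\}$. Hence $\Pi=\frac12|x-x_0|^2$, that is, $u=U(\cdot-x_0)$.
\end{proof}

The hypothesis of Theorem \ref{main} concerns $P$, while Theorem \ref{teo1} prescribes $M$. The cubic penalty in $\F_c$ connects the two, through \eqref{infF}.

\begin{proof}[{\bf Proof of Theorem \ref{teo1}}]
Rescale each solution of Proposition \ref{branch} with $\theta>0$ to $\la=\mu=1$. Theorem \ref{main} is invariant under this scaling. In terms of the original profile, the new mass is $(\la/\mu)^{3/2}M(U)$. This quantity is continuous on the connected set of Proposition \ref{branch}, and it vanishes exactly when $\theta=0$. Let $m_0$ be its value at a point with $\theta=1$. Then every $m\in(0,m_0]$ is the mass of a rescaled solution $U_m$. For $m=m_0$ we take the one with $\theta=1$.

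(1) Let $U=U_m$ have frequency $\omega$, and put $c_*=\omega/(6m^2)$. By \eqref{poh},
$$\inf\F_{c_*}\le\F_{c_*}(U)=-\tfrac12T(U)+c_*m^3=-\tfrac1{12}P(U).$$
So there is $c\ge c_*$ with $\inf\F_c=-\frac1{12}P(U)$. Apply Lemma \ref{cc} to any minimizing sequence for $\F_c$. By \eqref{infF},
$$\bar P=P(U),\qquad\bar T-2c\bar M^3=T(U)-2c_*m^3.$$
In particular Theorem \ref{main} applies to each $u_k$. Summing over $k$ gives $\omega\bar M-\bar T\ge\omega m-T(U)$, and therefore
$$\omega\bar M-2c_*\bar M^3\ge\omega\bar M-2c\bar M^3\ge\omega m-2c_*m^3.$$
The function $\tau\mapsto\omega\tau-2c_*\tau^3$ has a strict maximum on $[0,\infty)$ at $\tau=m$. Hence $\bar M=m$, $c=c_*$, and every $u_k$ gives equality in \eqref{ineq}. So there is exactly one $u_k$, and it is a translate of $U$.

By Lemma \ref{cc}, every minimizing sequence for $\F_{c_*}$ converges to $U$ in $H^1$, up to translations and phases. Since $U$ has mass $m$, this applies to the minimizing sequences for $\E_m$.

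(2) Let $\omega_0$ be the frequency of $U_{m_0}$. By \eqref{ratios} and \eqref{poh}, this function satisfies $D=2T$ and $\omega_0m_0=T=-2\E_{m_0}$. Theorem \ref{main} says that $T\le\omega_0M$ for all positive solutions. Given $u\ne0$, take $c=\omega_0/(6M(u)^2)$. By \eqref{infF},
$$\E(u)+cM(u)^3\ge\inf\F_c\ge-\tfrac12\omega_0\bar M+c\bar M^3\ge-\tfrac12\omega_0M(u)+cM(u)^3.$$
Thus $\E(u)\ge-\frac12\omega_0M(u)$. In case of equality $u$ minimizes $\F_c$. Up to a phase it is then a positive solution with $T=\omega_0M$, hence a translate of $U_{m_0}$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{teo2}}]
If $v(x)=\la^{3/2}u(\sqrt\la\,x)$, then
\begin{equation}\label{scal}
I_\la(u)=\la^{-5/2}\Big(\E(v)+\frac\la2M(v)\Big).
\end{equation}
By Theorem \ref{teo1}(2), this is nonnegative if $\la\ge\omega_0$. If $\la<\omega_0$, it is negative for $v=U_{m_0}$. So $\la_0=\omega_0$.

Theorem \ref{teo1}(2) also reads $\frac38P\le\frac12T+\frac14D+\frac12\la_0M$. Inequality \eqref{sharp} is invariant under $u\mapsto au(b\,\cdot)$, so we may assume that the three terms on the right are equal. Then the two inequalities coincide, and so do their equality cases.
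\end{proof}

\begin{remark}
By the argument of Cazenave and Lions \cite{cl}, Theorem \ref{teo1}(1) implies that each standing wave $U_m$, $0<m\le m_0$, is orbitally stable, the orbit consisting of its translations and changes of phase.
\end{remark}

\section{The nonradial case}

Fix $\la<\la_0$ and put $\gamma=\la_0/\la-1$. By \eqref{scal} and Theorem \ref{teo1}(2),
\begin{equation}\label{J}
J(u):=I_\la(u)+\frac\gamma2M(u)\ge0.
\end{equation}
Among nonnegative functions, equality holds only for $0$ and the translates of $W$. Note that $M(W)=\la^{-3/2}m_0$.

\begin{proof}[{\bf Proof of Theorem \ref{teo3}}]
\emph{Step 1: upper bound.} Let $v\in C_0^\infty(B(0,l))$ be radial and close to $W$ in $H^1$. Choose $N\sim\gamma R/(\la M(v))$ independent uniform points on the sphere of radius $R-l$. The expectation of $\sum_{i\ne k}|x_i-x_k|^{-1}$ is at most $N^2/(R-l)$. The expected number of pairs closer than $2l$ is bounded. Select a configuration whose sum is at most $(1+o(1))N^2/R$ and which has $o(N)$ close pairs, and discard those pairs. By Newton's theorem, $\sum v(\cdot-x_i)$ has energy at most
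$$NI_\la(v)+\frac{\la}{4R}N^2M(v)^2+o(R).$$
Letting $v\to W$, we get
\begin{equation}\label{upper}
\limsup_{R\to\infty}\frac{I_\la(u_R)}R\le-\frac{\gamma^2}{4\la}.
\end{equation}

\emph{Step 2: a priori bounds.} Write $u=u_R$, extended by zero, and $\phi=u^2\star|x|^{-1}$. For large $R$, $u$ is positive in the ball. There $-\Delta(u-\phi)\le u^{5/3}-u-4\pi u^2\le0$, so $u\le\phi$, as in \cite{jfa}. At a maximum point of $u$ we get $\la u\le u^{2/3}$. Hence $u\le\la^{-3}$. Next,
$$-\Delta(\phi+u^2)\le u^2(4\pi+2u^{2/3}-2\la\phi)\quad\text{in }\R^3,$$
so the maximum principle bounds $\phi$ as well. By elliptic estimates the $u_R$ are uniformly Lipschitz. Finally, $I_\la(u)\le0$, $P\le CM$ and $D\ge M^2/(2R)$ give $M+P+D\le CR$.

\medskip
\emph{Step 3: the macroscopic charge.} Along a subsequence, the measures $R^2u_R(Rx)^2dx$ converge weakly to a measure $\varrho$ on the closed unit ball. Its Coulomb energy $\mathcal D(\varrho)=\iint|x-x'|^{-1}d\varrho\,d\varrho$ is finite.

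Take $\chi\in C_0^\infty((0,1)^3)$ with $0\le\chi\le1$ and $\int\chi^{8/3}\ge1-\delta$. Apply \eqref{J} to $\chi((\cdot-\xi)/l)\,u$ and integrate with respect to $l^{-3}d\xi$. This yields
$$I_\la(u)\ge\frac\la4\iint_{|x-x'|>2l}\frac{u(x)^2u(x')^2}{|x-x'|}-\frac\gamma2M(u)-(C\delta+C_\delta l^{-2})R.$$
Let $R\to\infty$, then $l\to\infty$, then $\delta\to0$. With $|\varrho|$ the total mass,
$$\liminf\frac{I_\la(u_R)}R\ge\frac\la4\mathcal D(\varrho)-\frac\gamma2|\varrho|\ge\frac\la4|\varrho|^2-\frac\gamma2|\varrho|\ge-\frac{\gamma^2}{4\la}.$$
By \eqref{upper} all these are equalities. This gives the limit of the energy. It also shows that $\varrho$ is $\gamma/\la$ times the equilibrium measure of the ball, that is, of the uniform probability on the sphere. Its potential equals $\gamma/\la$ on the closed ball.

\medskip
\emph{Step 4: local limits.} Let $x_R\in B(0,R)$. Along a subsequence, $u_R(x_R+\cdot)\to v$ locally uniformly. We show that $v$ is $0$ or a translate of $W$.

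Take smooth $\chi_n,\tilde\chi_n\ge0$ with uniformly bounded gradients and $\chi_n^2+\tilde\chi_n^2=1$, such that $\chi_n=1$ for $|x|\le n$ and $\chi_n=0$ for $|x|\ge n+1$. Minimality gives $I_\la(u_R)\le I_\la(\tilde\chi_n(\cdot-x_R)u_R)$. We expand this inequality and let $R\to\infty$. By Step 3, the charge at distance more than $\delta R$ from $x_R$ creates near $x_R$ a potential whose limit tends to $\gamma/\la$ as $\delta\to0$. For the charge at bounded distance we use Fatou's lemma. We obtain
\begin{equation}\label{cut}
J(\chi_nv)+\frac\la2\iint\frac{(\chi_nv)^2(x)(\tilde\chi_nv)^2(x')}{|x-x'|}\le Ca_n,\qquad a_n=\int_{n<|x|<n+1}v^2.
\end{equation}
Assume $v\ne0$, and let $\Sigma_n=\int_{|x|>n}v^2/|x|$. By \eqref{J} and \eqref{cut}, $\Sigma_n$ is finite and
$$\Sigma_{n+1}\int_{|x|<n}v^2\le Ca_n\le C(n+1)(\Sigma_n-\Sigma_{n+1}).$$
If $v\notin L^2$, then $(1+3/n)\Sigma_{n+1}\le\Sigma_n$ for large $n$. So $\Sigma_n=O(n^{-3})$ and $\sum a_n<\infty$, a contradiction. Hence $v\in L^2\cap L^\infty$. Letting $n\to\infty$ in \eqref{cut} gives $v\in H^1$ and $J(v)\le0$. So $v$ is a translate of $W$.

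\medskip
\emph{Step 5: the droplets.} Among the local maximum points of $u_R$ in $B(0,R)$, choose a maximal family $x_1^R,\dots,x_{N_R}^R$ with mutual distances at least $1$. The equation gives $u_R(x_i^R)\ge1$. By Step 4 and interior estimates, $u_R(x_i^R+\cdot)\to W$ in $C^1_{loc}$, uniformly in $i$. Here we used that the origin is the only critical point of $W$. For the same reason the mutual distances tend to infinity.

Step 4 also shows that, for each $\delta>0$, the set $\{u_R\ge\delta\}$ stays within a bounded distance of the $x_i^R$. Outside this set $-\Delta u_R+\frac12u_R\le0$ if $\delta$ is small. By the maximum principle,
$$u_R\le C\sum_ie^{-|x-x_i^R|/2}.$$
This gives the convergence in $L^\infty$. It also bounds the mass outside $\bigcup B(x_i^R,l)$ by $CN_Re^{-l/4}$. Therefore
$$\frac{M(W)}R\sum_i\delta_{x_i^R/R}\rightharpoonup\varrho.$$
The equidistribution follows, and $N_R/R\to\gamma/(\la M(W))=(\la_0-\la)/(m_0\sqrt\la)$.
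\end{proof}

\end{document}
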